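\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\e}{\epsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Furstenberg-type estimates for general profiles]{Furstenberg-type estimates under general non-concentration profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

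\begin{document}

\begin{abstract}
We find the sharp exponent in the $\delta$-discretised Furstenberg problem when the points obey an arbitrary non-concentration profile and the directions obey any subadditive one. This extends recent estimates of Orponen and Shmerkin for Frostman directions. The formula can fail without subadditivity; in that case we determine the gain over the trivial bound within a factor of $3$. The main tool is a sharp incidence estimate in terms of sumsets of scales.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The discretised Furstenberg problem asks how small a family of $\delta$-tubes can be, if many of the tubes pass through each square of a given family. Under Frostman hypotheses it was solved by Ren and Wang \cite{RW}, following work of Orponen and Shmerkin \cite{OS23,OSabc}. To state their result, let a \emph{$(\delta,M)$-configuration} consist of a non-empty family $\cP$ of dyadic $\delta$-squares, a family $\cT$ of dyadic $\delta$-tubes, and, for each $p\in\cP$, a family $\cT(p)\subset\cT$ of at least $M>0$ tubes meeting $p$. We write $\sigma(p)$ for the set of slopes of $\cT(p)$. The remaining terminology is in Section \ref{sec:prelim}.

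\begin{thm}[{\cite[Theorem 4.1]{RW}}]\label{thm:RW}
Let $s\in(0,1]$, $t\in(0,2]$ and $\eta>0$, and let $\e,\delta>0$ be sufficiently small. If $\cP$ is a Frostman $(\delta,t,\delta^{-\e})$-set and every $\sigma(p)$ is a Frostman $(\delta,s,\delta^{-\e})$-set, then
\[
|\cT|\ge M\delta^{-\min\{t,(s+t)/2,1\}+\eta}.
\]
\end{thm}

Orponen and Shmerkin \cite[Theorem 1.2]{OSmild} recently weakened the hypothesis on $\cP$ to the single-scale condition of \cite{Sh}. If $0<u\le\min\{t,2-t\}$ and
\begin{equation}\label{eq:single}
|\cP|=\delta^{-t},\qquad |\cP\cap Q|\le\delta^u|\cP|\quad\text{for all dyadic squares $Q$ of side }\delta^{1-t/2},
\end{equation}
they obtain the sharp exponent $(t+su)/2$. The slope sets are still required to be $s$-Frostman at all scales. Our aim is to allow general conditions on the squares and on the slopes at the same time.

\begin{definition}
A \emph{$d$-gauge} is a non-decreasing $d$-Lipschitz function $f\colon[0,1]\to\R$ with $f(0)=0$. A non-empty family $\mathcal A$ of dyadic $\delta$-cubes in $\R^d$ is a \emph{$(\delta,f,C)$-set} if
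\[
|\mathcal A\cap Q|\le C\delta^{f(x)}|\mathcal A|\quad\text{for all dyadic cubes $Q$ of side }\delta^x,\ x\in[0,1].
\]
Let $f$ be a $2$-gauge and $g$ a $1$-gauge. A configuration has \emph{type $(f,g,\e)$} if $\cP$ is a $(\delta,f,\delta^{-\e})$-set and every $\sigma(p)$ is a $(\delta,g,\delta^{-\e})$-set. The \emph{sharp exponent} $\Gamma(f,g)$ is the supremum of those $\zeta$ for which, for some $\e>0$ and all small $\delta$, every configuration of type $(f,g,\e)$ satisfies $|\cT|\ge M\delta^{-\zeta}$.
\end{definition}

Frostman conditions correspond to linear gauges. We call $g$ \emph{subadditive} if $g(y_1+y_2)\le g(y_1)+g(y_2)$ whenever $y_1+y_2\le1$. Concave gauges are subadditive, and so are many staircase-shaped ones. Here is the main result.

\begin{thm}\label{thm:main}
Let $g\not\equiv0$ be a subadditive $1$-gauge and let $\eta>0$. There are $\e,\delta_0>0$, depending only on $g$ and $\eta$, such that for every $2$-gauge $f$ and every $\delta\le\delta_0$, each $(\delta,M)$-configuration of type $(f,g,\e)$ satisfies $|\cT|\ge M\delta^{-\Phi(f,g)+\eta}$, where
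\begin{equation}\label{eq:Phi}
\Phi(f,g):=\min_{0\le a\le b\le1}\Big\{\frac{f(a)+f(b)+g(b-a)}{2}+1-b\Big\}.
\end{equation}
The exponent is sharp for every such pair: $\Gamma(f,g)=\Phi(f,g)$.
\end{thm}

Condition \eqref{eq:single} is encoded by the smallest $2$-gauge with $f(1-t/2)\ge u$ and $f(1)\ge t$, namely
\[
f_{t,u}(x):=\max\{0,\ u-2(1-t/2-x)_+,\ t-2(1-x)\}.
\]

\begin{cor}\label{cor:single}
If $0<u\le\min\{t,2-t\}$ and $g\not\equiv0$ is a subadditive $1$-gauge, then $\Gamma(f_{t,u},g)=(t+g(u))/2$.
\end{cor}

The case $g(y)=sy$ is \cite[Theorem 1.2]{OSmild}. The case $g(y)=s\min\{y,u\}$ shows that the Frostman condition in that theorem is only needed at scales above $\delta^u$. Taking $g(y)=sy$, and $f$ either of the form $(\tau-t(1-x))_+$ or a sum of two such functions, Theorem \ref{thm:main} also gives the Katz--Tao estimates \cite[Theorems 1.4--1.5]{OSmild}. As usual, there is a consequence for the projections $\pi_\theta(x,y)=y-\theta x$.

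\begin{cor}\label{cor:proj}
Let $f,g,\eta$ be as in Theorem \ref{thm:main}, and let $\e,\delta$ be sufficiently small. If $\cP$ is a $(\delta,f,\delta^{-\e})$-set and $\sigma\subset\delta\Z\cap[-1,1)$ is a $(\delta,g,\delta^{-\e})$-set, then some $\theta\in\sigma$ satisfies
\[
|\pi_\theta(\cP')|_\delta\ge\delta^{-\Phi(f,g)+\eta},\qquad \cP'\subset\cP,\ |\cP'|\ge\delta^\e|\cP|.
\]
\end{cor}

The second main result needs no subadditivity. In it, non-concentration of the squares is measured along the tubes. Let $\cF$ be the class of finite unions of closed subintervals of $[0,1]$. For $E,S\in\cF$ write
\[
E(x):=|E\cap[0,x]|,\qquad E\oplus S:=(E+S)\cap[0,1].
\]
For $1$-gauges $h,g$, put
\[
\Sigma(h,g):=\lim_{\e\to0}\,\inf\{|E\oplus S|:\ E,S\in\cF,\ E(\cdot)\ge h-\e,\ S(\cdot)\ge g-\e\}.
\]

\begin{thm}\label{thm:sumset}
Let $h,g$ be arbitrary $1$-gauges, let $\eta>0$, and let $\e,\delta$ be sufficiently small. Let $\cI\subset\cP\times\cT$ be a set of intersecting pairs. Assume that for each square occurring in $\cI$, the slopes of the tubes paired with it form a $(\delta,g,\delta^{-\e})$-set, and that for each tube occurring in $\cI$, the first coordinates of the squares paired with it form a $(\delta,h,\delta^{-\e})$-set. Then
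\[
|\cI|\le\delta^{\Sigma(h,g)-\eta}|\cP||\cT|.
\]
The exponent $\Sigma(h,g)$ is sharp for all $h$ and $g$.
\end{thm}

It is natural to ask whether $\Gamma=\Phi$ as soon as $g$ is \emph{positive}, meaning that $g(y)>0$ for $y>0$. This is a two-ends condition, and it gives the trivial bound $\Gamma(f,g)\ge f(1)/2$. The answer is no. Nevertheless, the gain over the trivial bound is always comparable to a one-dimensional quantity. Put
\[
\Delta(f,g):=\lim_{\e\to0}\,\inf_{E,S}\Big\{|E\oplus S|+\max_{x\in[0,1]}\big(f(x)-2E(x)\big)\Big\}-\frac{f(1)}2\ \ge0,
\]
where the infimum is over $E,S\in\cF$ with $0\in S$ and $S(\cdot)\ge g-\e$.

\begin{thm}\label{thm:all}
For every $2$-gauge $f$ and every positive $1$-gauge $g$,
\[
\tfrac13\Delta(f,g)\le\Gamma(f,g)-\tfrac12f(1)\le\Delta(f,g).
\]
In particular, there is a power gain over the trivial bound if and only if $\Delta(f,g)>0$.
\end{thm}

We make this explicit when the slopes, like the squares, satisfy a single-scale condition. For $0<\kappa\le v\le w\le1$, let $g_{\kappa,v,w}$ be the smallest $1$-gauge with $g(y)\ge\kappa y$ and $g(w)\ge v$. Thus an interval of length $\delta^w$ holds at most a $\delta^v$-fraction of the slopes, and the Frostman exponent $\kappa$ may be arbitrarily small.

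\begin{thm}\label{thm:both}
Let $0<u\le\min\{t,2-t\}$ and $0<\kappa\le v\le w\le1$, and set
\[
\Lambda:=\Big(\min_{j\ge1,\ j\in\N}\big(u/j+jv\big)-w\Big)_+.
\]
Then
\[
\min\Big\{\frac v2,\frac\Lambda{10}\Big\}\le\Gamma(f_{t,u},g_{\kappa,v,w})-\frac t2\le\frac v2.
\]
If $4u\le\min\{t,2-t\}$, the middle quantity is also at most $2\Lambda+O_{u,v}(\kappa)$.
\end{thm}

So for such $u$, a gain independent of $\kappa$ exists exactly when $w<\min_j(u/j+jv)$, and the gain equals $v/2$ once $\Lambda\ge5v$. For $w=u$ and $v=u/4$ we have $\Lambda=0$, although \eqref{eq:Phi} predicts a gain of $u/8$. Hence subadditivity cannot be replaced by positivity in Theorem \ref{thm:main}, or even in Corollary \ref{cor:single}. We have not found the exact value of $\Gamma(f,g)$ for general non-subadditive $g$. It remains open even in Theorem \ref{thm:both} when $0<\Lambda<5v$.

Several other works vary the hypothesis on the slopes, while keeping a Frostman or Katz--Tao condition on $\cP$. The two-ends estimates of Wang and Wu \cite{WW24,WW25} essentially give $\Gamma=\Phi$ for linear $f$ and all positive $g$. Demeter and O'Regan \cite{DO} obtain a gain from three separated families of slopes, and ask for the weakest condition that yields one; Theorem \ref{thm:all} answers this within the class of positive gauges. The papers \cite{OSspread,CSWZ} obtain the exponent $\min\{t,1\}$ from a stronger, local, condition on the slopes. The method of \cite{OSmild} would give Theorem \ref{thm:main} for linear $g$, and we expect that combining it with \cite{WW25} would give another proof of Corollary \ref{cor:single}. However, that method only sees the convex minorant of $f$, which does not determine \eqref{eq:Phi} in general.

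The only incidence estimate we use is Theorem \ref{thm:RW}. The new ingredient is Lemma \ref{lem:split}. Roughly, we divide the incidences into boxes of length $\delta^x$, angular width $\delta^y$ and thickness $\delta^{x+y}$, and inside each box we replace the incidence graph by a complete bipartite graph. The result is a configuration at scale $\delta^{x+y}$ whose local branching is at least that of the original. Since $(x,y)$ can be chosen afresh at each step, we gain at \emph{every} scale $\delta^{x+y}$ such that the squares on a tube branch at $\delta^x$ and the slopes branch at $\delta^y$. This is proved in Section \ref{sec:split}. Sections \ref{sec:main} and \ref{sec:others} contain the proofs of the estimates, and Section \ref{sec:sharp} the examples.

\begin{remark}
The boxes above are the phase-space rectangles of Cohen, Pohoata and Zakharov \cite{CPZ}. For $y=0$, Lemma \ref{lem:split} is an entropy form of the multiscale decomposition in \cite{OS23}, and rescaling inside tubes is used in \cite{WW24,WW25}. Conditionally independent copies are a standard device in information theory \cite{ZY}. Lemma \ref{lem:ST} is an incidence form of the $ABC$ theorem \cite{OSabc}, obtained by bootstrapping in the spirit of \cite{OSW}. Lemma \ref{lem:Bes} is modelled on an inequality of Besicovitch \cite{Bes,Mann}, and Lemma \ref{lem:Frob} on the use of Kneser's theorem in the Frobenius problem \cite{Dix}.
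\end{remark}

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Dyadic squares and tubes}
All scales $\delta$ are dyadic, and all squares lie in $[-1,1)^2$. For $(\theta,c)\in\delta\Z^2$ with $\theta\in[-1,1)$, the \emph{dyadic $\delta$-tube} with slope $\theta$ and intercept $c$ is the union of the lines $y=\theta'x+c'$ with $(\theta',c')\in(\theta,c)+[0,\delta)^2$. We identify dyadic cubes with their lower left corners, and tubes with their parameters. Only $O(1)$ tubes of a given slope meet a given square. We write $|A|_\delta$ for the number of dyadic $\delta$-cubes meeting $A$. A \emph{Frostman $(\delta,s,C)$-set} is a $(\delta,f,C)$-set with $f(x)=sx$.

We treat the numbers $\delta^x$ as dyadic, since rounding them only affects constants. For a number or vector $U$, let $U_x$ denote $U$ rounded down to the grid of mesh $\delta^x$.

\subsection{Entropy in the limit}
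We work along a sequence $\delta=\delta_n\to0$, suppress the index $n$, and take logarithms to the base $1/\delta$. A \emph{variable} is a sequence of random variables $U$, each taking at most $\delta^{-O(1)}$ values. Let $\iota(U)$ be the random variable which equals $-\log\PP(U=\xi)$ on the event $\{U=\xi\}$. We call $U$ \emph{regular} if $\iota(U)$ converges in probability to a constant, which we denote by $H(U)$.

If $U$ takes at most $\delta^{-C}$ values, then $\PP(\iota(U)>C+r)\le\delta^r$. So $H(U)$ is also the limit of the Shannon entropies of $U$. Consequently the conditional entropies $H(U\mid V)$ and the mutual informations $I(U;V\mid W)$, defined from $H$ by the usual formulas, satisfy the usual inequalities.

\begin{lem}\label{lem:reg}
Given countably many variables, one may pass to a subsequence and condition on an event $\Omega$ of probability $\delta^{o(1)}$ so that all of them become regular. Under the conditioned law, each original function $\iota(U)$ converges in probability to the new value $H(U)$. Variables which were already regular keep their value of $H$.
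\end{lem}

\begin{proof}
Fix $N$. Outside an event of probability $o(1)$, the first $N$ functions $\iota(U)$ are bounded, and the convergent ones are within $1/N$ of their limits. By pigeonholing, there is an event $\Omega$ of probability $\gtrsim_N1$ on which, in addition, all $N$ functions are within $1/N$ of constants. Let $N\to\infty$ slowly, and pass to a subsequence along which the constants converge.

It remains to compare the two laws. We have $\PP(U=\xi\mid\Omega)\le\PP(U=\xi)/\PP(\Omega)$. On the other hand, for $r>0$, the values $\xi$ with $\PP(U=\xi\mid\Omega)<\delta^r\PP(U=\xi)$ have total conditional probability at most $\delta^r$. So conditioning changes $\iota(U)$ by $o(1)$ in probability.
\end{proof}

We apply this lemma silently whenever new variables appear, so that all tuples under discussion are regular. Real parameters cause no difficulty: if $(U_x,V)$ is regular for rational $x$, it is regular for all $x$, by monotonicity and the Lipschitz continuity of $x\mapsto H(U_x,V)$.

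\subsection{Models and their profiles}
\begin{definition}
A \emph{model of depth $z>0$} is a pair of variables $p=(X,Y)\in[-1,1)^2$ and $\ell=(\Theta,Z)\in[-1,1)\times\R$ such that $p=p_z$, $\ell=\ell_z$, and
\[
|Y-\Theta X-Z|\le\delta^{z-o(1)}.
\]
Its \emph{information} is $I:=I(p;\ell)$. Its \emph{profile} consists of the functions
\[
\phi(x):=H(p_x),\qquad\beta(x):=H(X_x\mid\ell),\qquad\gamma(y):=H(\Theta_y\mid p)\qquad\text{on }[0,z].
\]
\end{definition}

These functions are non-decreasing and vanish at $0$. The first is $2$-Lipschitz and the other two are $1$-Lipschitz. Since $X_x$ and $\ell$ determine $p_x$ up to $\delta^{-o(1)}$ choices,
\begin{equation}\label{eq:I}
I(p_x;\ell)=\phi(x)-\beta(x),\qquad I=\phi(z)-\beta(z).
\end{equation}

We use two further properties. The first is \emph{scaling}: replacing $\delta$ by $\delta^z$ turns a model of depth $z$ into one of depth $1$, with information $I/z$ and profile $\phi(z\,\cdot)/z$, $\beta(z\,\cdot)/z$, $\gamma(z\,\cdot)/z$. The second is \emph{compactness}: the set of profiles of depth $1$ is compact in the uniform norm. Indeed, given a sequence of models, the Arzel\`a--Ascoli theorem provides a subsequence along which the profiles and the numbers $H(\ell)$ converge. Taking a sufficiently late term from each model produces a model with the limiting profile. By \eqref{eq:I}, the informations converge too.

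\begin{lem}\label{lem:dict}
\begin{enumerate}[(a)]
\item Suppose that along a sequence $\delta\to0$ there are configurations of type $(f_n,g,o(1))$ with $f_n\to f$ uniformly and $|\cT|\le M\delta^{-\zeta-o(1)}$. Then there is a model of depth $1$ with $\phi\ge f$, $\gamma\ge g$ and $I\le\zeta$.
\item Let $s\in(0,1]$ and $t\in(0,2]$. A model of depth $1$ with $\phi(x)\ge tx$ and $\gamma(y)\ge sy$ has $I\ge\min\{t,(s+t)/2,1\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Choose $p$ uniformly from $\cP$ and then $\ell$ uniformly from $\cT(p)$. Pointwise,
\[
\iota(p_x)\ge f(x)-o(1),\quad\iota(p,\Theta_y)-\iota(p)\ge g(y)-o(1),\quad\iota(p,\ell)-\iota(p)\ge\log M.
\]
Also $\ell$ takes at most $|\cT|$ values. Apply Lemma \ref{lem:reg}, and use $I=H(\ell)-H(\ell\mid p)$.

(b) Fix $N$. Let $\Omega$ be the set of pairs $(p,\ell)$ at which $\iota(\ell)$, $\iota(p,\ell)$, $\iota(p_{i/N})$ and $\iota(p,\Theta_{i/N})$, $0\le i\le N$, are within $1/N$ of their limits. Shrink $\Omega$ so that $j:=\lfloor(Y-\Theta X-Z)/\delta\rfloor$ is constant on it, keeping $\PP(\Omega)\ge\delta^{o(1)}$. For $(p,\ell)\in\Omega$, the tube $(\Theta,Z+j\delta)$ meets the square $p$.

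Let $\cP$ consist of the squares with $\PP(\Omega\mid p)\ge\PP(\Omega)/2$, and let $\cT(p)$ consist of the tubes arising from pairs $(p,\ell)\in\Omega$. The set $\cP$ has probability $\delta^{o(1)}$, and $\cT(p)$ has conditional probability $\delta^{o(1)}$. On each of these sets the point masses are constant up to a factor $\delta^{-O(1/N)}$. Hence the configuration has type $(\phi,\gamma,O(1/N))$, with $M\ge\delta^{-H(\ell\mid p)+O(1/N)}$ and $|\cT|\le\delta^{-H(\ell)-1/N}$. Apply Theorem \ref{thm:RW} and let $N\to\infty$.
\end{proof}

\section{Multiscale decomposition by resampling}\label{sec:split}

We write $\beta_1\succeq\beta$ if $\beta_1-\beta$ is non-decreasing on the domain of $\beta_1$.

\begin{lem}\label{lem:split}
Consider a model of depth $z$, and let $x,y\ge0$ with $0<x+y<z$. There are a \emph{coarse} model of depth $x+y$ and a \emph{fine} model of depth $z-x-y$, with profiles and informations indexed by $1$ and $2$ respectively, such that:
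\begin{enumerate}[(i)]
\item $\phi_1=\phi$, $\beta_1\succeq\beta$ and $\gamma_1\succeq\gamma$ on $[0,x+y]$;
\item $\beta_2\succeq\beta(x+\cdot)$ and $\gamma_2\succeq\gamma(y+\cdot)$;
\item $I\ge I_1+I_2$. If $y=0$, then also $I\ge\phi(x)-\beta(x)+I_2$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $r=x+y$, and define
\[
K:=Y-\Theta_yX,\qquad K^*:=Z+(\Theta-\Theta_y)X_x,\qquad R:=(X_x,\Theta_y,K_r,K^*_r).
\]
We have the identity
\begin{equation}\label{eq:key}
K-K^*=(Y-\Theta X-Z)+(\Theta-\Theta_y)(X-X_x).
\end{equation}
Hence $|K-K^*|\le\delta^{r-o(1)}$, and therefore
\begin{equation}\label{eq:common}
H(R\mid p,\Theta_y)=H(R\mid\ell,X_x)=0.
\end{equation}
Moreover, each level set of the map $(p,\ell)\mapsto R$ is a Cartesian product. Indeed, once the first two entries of $R$ are prescribed, the first and third impose conditions on $p$ only, and the second and fourth on $\ell$ only.

\emph{The coarse model.} Given $R$, sample $\tilde p$ and $\tilde\ell$ independently from the conditional laws of $p$ and $\ell$. Then $(\tilde p,R)$ has the law of $(p,R)$, and $(\tilde\ell,R)$ has the law of $(\ell,R)$. By the product property, $R$ is the same function of $(\tilde p,\tilde\ell)$ as it is of $(p,\ell)$. So \eqref{eq:key} gives $|\tilde Y-\tilde\Theta\tilde X-\tilde Z|\le\delta^{r-o(1)}$, and $(\tilde p_r,\tilde\ell_r)$ is a model of depth $r$ with $\phi_1=\phi$.

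If $U$ is a function of $(\tilde p,R)$ and $V$ is a function of $(\tilde\ell,R)$, then
\[
\iota(U,V,R)=\iota(U,R)+\iota(V,R)-\iota(R).
\]
The same identity therefore holds for $H$, and it survives further uses of Lemma \ref{lem:reg}. In particular $H(\tilde p,\tilde\ell)=H(p,R)+H(\ell,R)-H(R)$. Since $R$ is a function of $(p,\ell)$, this gives
\begin{equation}\label{eq:chain}
I_1\le I(\tilde p;\tilde\ell)=I-I(p;\ell\mid R).
\end{equation}

Let $0\le x'<x''\le r$. Then $\beta_1(x'')-\beta_1(x')\ge H(\tilde X_{x''}\mid\tilde X_{x'},\tilde\ell)$. If $x''\le x$, the right side equals $\beta(x'')-\beta(x')$, because $(\tilde X_x,\tilde\ell)$ has the law of $(X_x,\ell)$. If $x'\ge x$, it is at least
\[
H(\tilde X_{x''}\mid\tilde X_{x'},\tilde\ell,R)=H(X_{x''}\mid X_{x'},R)\ge H(X_{x''}\mid X_{x'},\ell,R)=\beta(x'')-\beta(x'),
\]
where the last step uses \eqref{eq:common}. Thus $\beta_1\succeq\beta$. Exchanging the roles of $(X,x,\ell)$ and $(\Theta,y,p)$ gives $\gamma_1\succeq\gamma$.

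\emph{The fine model.} By Markov's inequality and a diagonal argument, we can condition on a value of $R$ (depending on $n$) so that each of countably many given variables $U$ is regular with entropy $H(U\mid R)$. Let $p^{(2)}$ and $\ell^{(2)}$ be the vectors
\[
\Big(\frac{X-X_x}{\delta^x},\frac{K-K_r}{\delta^r}\Big)\quad\text{and}\quad\Big(\frac{\Theta-\Theta_y}{\delta^y},\frac{K^*-K_r}{\delta^r}\Big),
\]
rounded down to the grid of mesh $\delta^{z-r}$. Dividing \eqref{eq:key} by $\delta^r$ shows that they form a model of depth $z-r$. Given $R$, they are functions of $p$ and of $\ell$ respectively. Hence $I_2\le I(p;\ell\mid R)$, and \eqref{eq:chain} gives $I\ge I_1+I_2$. Also, for $0\le x'<x''\le z-r$,
\[
\beta_2(x'')-\beta_2(x')\ge H(X_{x+x''}\mid X_{x+x'},\ell,R)=\beta(x+x'')-\beta(x+x').
\]
The same argument applies to $\gamma_2$.

Finally, if $y=0$, then $R$ and $p_x$ determine each other up to $\delta^{-o(1)}$ choices. So $I(p;\ell\mid R)=I-I(p_x;\ell)$, and \eqref{eq:I} completes the proof.
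\end{proof}

We refer to this construction as \emph{splitting at $(x,y)$}. The fine models will be estimated by the following consequence of Theorem \ref{thm:RW}.

\begin{lem}\label{lem:ST}
For $\alpha,s\in(0,1]$ and $\eta>0$ there is $\e>0$ with the following property. If a model of depth $\rho$ satisfies $\beta(r)\ge\alpha r-\e\rho$ and $\gamma(r)\ge sr-\e\rho$ on $[0,\rho]$, then $I\ge(\min\{1,\alpha+s\}-\eta)\rho$.
\end{lem}

\begin{proof}
By scaling and compactness it suffices to treat $\rho=1$ and $\e=\eta=0$. Let $m$ be the infimum of $I$ over such models, and suppose that $m<\min\{1,\alpha+s\}$. Split one of these models at $(x,0)$, where $0<x<1$. After scaling, the coarse model belongs to the same class, so $I_1\ge mx$. By \eqref{eq:I},
\[
\phi(x)=I_1+\beta_1(x)\ge(m+\alpha)x.
\]
Now Lemma \ref{lem:dict}(b) gives $m\ge\min\{m+\alpha,(m+\alpha+s)/2,1\}>m$, a contradiction.
\end{proof}

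\begin{prop}\label{prop:sum}
Consider a model of depth $z$, and let $0\le a<z$. There is a measurable function $k\colon[a,z]\to[0,1]$ such that
\[
\int_a^zk\le I-\phi(a)+\beta(a),
\]
and such that
\begin{equation}\label{eq:k}
k(x+y)\ge\min\{1,\beta'(x)+\gamma'(y)\}
\end{equation}
whenever $x>a$, $y>0$, $x+y<z$, and both derivatives exist and are positive.
\end{prop}

\begin{proof}
For $a<r\le z$, call a model of depth $r-a$ an \emph{$r$-competitor} if its profile satisfies $\tilde\beta\succeq\beta(a+\cdot)$ and $\tilde\gamma\succeq\gamma$. Let $J(r)\ge0$ be the infimum of the informations of all $r$-competitors. Splitting the given model at $(a,0)$, or using the model itself if $a=0$, shows that $J(z)\le I-\phi(a)+\beta(a)$. By Lemma \ref{lem:split}(i) and (iii), $J$ is finite and non-decreasing.

Let $x,y$ be as in the statement, and let $\rho>0$ be small. Split any $(x+y+\rho)$-competitor at $(x-a,y)$. The coarse model is an $(x+y)$-competitor. The fine model has depth $\rho$, and
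\[
\beta_2(r)\ge\beta(x+r)-\beta(x)\ge\beta'(x)r-o(\rho),\qquad\gamma_2(r)\ge\gamma'(y)r-o(\rho)
\]
on $[0,\rho]$, with errors that do not depend on the competitor. By Lemma \ref{lem:ST},
\[
J(x+y+\rho)\ge J(x+y)+\big(\min\{1,\beta'(x)+\gamma'(y)\}-o(1)\big)\rho.
\]
Set $k=\min\{1,J'\}$ where $J'$ exists, and $k=1$ on the remaining null set. Then \eqref{eq:k} holds, and $\int_a^zk\le J(z)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The idea is to pass to a coarser scale for as long as this lowers the information at unit rate. At the scale where this is no longer possible, we combine Proposition \ref{prop:sum} with the following lemma, which is the only place where subadditivity is used.

\begin{lem}\label{lem:Bes}
Let $g\not\equiv0$ be a subadditive $1$-gauge and $0<\lambda\le1$. Let $\beta,\gamma$ be non-decreasing $1$-Lipschitz functions on $[0,\lambda]$ which vanish at $0$, with $\beta>0$ on $(0,\lambda]$ and $\gamma\ge g$. Suppose that a measurable function $k\colon[0,\lambda]\to[0,1]$ satisfies \eqref{eq:k}, with $a=0$ and $z=\lambda$, and that
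\[
\beta'(x)+\gamma'(\lambda-x)\le1\quad\text{for a.e. }x\in(0,\lambda).
\]
Then $\int_0^\lambda k\ge\beta(\lambda)+g(\lambda)$.
\end{lem}

\begin{proof}
Subadditivity gives $g(y)\le(y/r+1)g(r)$. Hence
\[
L:=\lim_{r\to0}g(r)/r=\sup_{y>0}g(y)/y\in(0,1].
\]
Let $E$ be the set of $x\in(0,\lambda)$ at which $\beta'(x)$ exists and is positive, and let $F:=\overline E\cup\{\lambda\}$. Let $W$ be the set of $z\in[0,\lambda]$ such that $\beta'(x)+\gamma'(z-x)\le1$ for a.e.\ $x\in(0,z)$. Equivalently, $z\in W$ if and only if
\begin{equation}\label{eq:W}
\beta(x'')-\beta(x')+\gamma(z-x')-\gamma(z-x'')\le x''-x',\qquad0\le x'\le x''\le z.
\end{equation}
The sets $F$ and $W$ are closed, and both contain $0$ and $\lambda$.

If $z\notin W$, then $\beta'(x)+\gamma'(z-x)>1$ for some $x$. Both terms are then positive, so $k(z)=1$. Next,
\begin{equation}\label{eq:F}
\int_c^{c+y}k\ge\gamma(y),\qquad c\in F,\quad0\le y\le\lambda-c.
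\end{equation}
This follows from \eqref{eq:k} if $c\in E$, and by continuity in general.

\emph{Step 1: $k-\beta'\ge L$ a.e.\ outside the symmetric difference $F\triangle W$.} Outside $F\cup W$ we have $k=1$ and $\beta'=0$ a.e. At a.e.\ point of $F\setminus E$ we have $\beta'=0$, and $k\ge L$ by \eqref{eq:F} and Lebesgue's differentiation theorem.

It remains to consider $E\cap W$. Since $\gamma\ge g$, there are points $y_n\to0$ with $\liminf\gamma'(y_n)\ge L$. As $k(\cdot+y_n)\to k$ in $L^1$, \eqref{eq:k} gives $k\ge\min\{1,\beta'+L\}$ a.e.\ on $E$. For $z\in E\cap W$, \eqref{eq:W} gives $\beta(z)-\beta(z-r)+g(r)\le r$. Thus $\beta'(z)+L\le1$, and Step 1 follows.

\emph{Step 2: blocks.} Call $[x,z]$ a \emph{block} if $z\in W$ and there is $c\in F\cap[x,z]$ with $(x,c)\cap W=\emptyset$ and $(c,z)\cap F=\emptyset$. By \eqref{eq:W} and \eqref{eq:F}, every block satisfies
\begin{align*}
\int_x^z(k-\beta')&=\int_x^c(1-\beta')+\int_c^zk\\
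&\ge\big(\gamma(z-x)-\gamma(z-c)\big)+\gamma(z-c)\ge g(z-x).
\end{align*}

We claim that $F\triangle W$ is covered by countably many blocks with disjoint interiors. Let $(\xi,\xi')$ be a component of $[0,\lambda]\setminus(F\cap W)$. In this interval, $F$ and $W$ are disjoint and relatively closed. So the points of $F\cup W$ in it fall into maximal runs, belonging alternately to $F$ and to $W$, and only finitely many runs meet any compact subinterval. Pair each $F$-run with the following $W$-run, or with $\{\xi'\}$ if there is none. If there is a $W$-run with no preceding $F$-run, pair it with $\{\xi\}$. The closed convex hull of each pair is a block, with $c$ the supremum of the first member of the pair. This proves the claim.

\emph{Step 3: summation.} Let the blocks have lengths $\lambda_i$, and put $\lambda_*=\lambda-\sum\lambda_i$. By the first two steps, and the subadditivity and continuity of $g$,
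\[
\int_0^\lambda(k-\beta')\ge\sum_ig(\lambda_i)+L\lambda_*\ge\sum_ig(\lambda_i)+g(\lambda_*)\ge g(\lambda).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
Call a model of depth $z\le1$ \emph{admissible} if $\phi\ge f$ and $\gamma\ge g$ on $[0,z]$. The $2$-gauges form a compact set, and $\Phi$ is continuous in $f$. So by Lemma \ref{lem:dict}(a) it suffices to show, for fixed $f$, that admissible models of depth $1$ have $I\ge\Phi(f,g)$. Put
\[
\Phi(z):=\min_{0\le a\le b\le z}\Big\{\frac{f(a)+f(b)+g(b-a)}2+z-b\Big\}.
\]
This function is continuous, and satisfies $\Phi(z)\le z$ and $\Phi(z)\le\Phi(z-\rho)+\rho$.

Suppose that the claim fails. Then, for some $\theta>0$, the functional $I-\Phi(z)+\theta z$ takes a negative value on admissible models. It is always at least $-z$, so the depths in a minimising sequence stay away from $0$. By scaling and compactness, the minimum is attained. Fix a minimiser and let $b$ be its depth. Then
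\begin{equation}\label{eq:contra}
I<\Phi(b).
\end{equation}

We first show that
\begin{equation}\label{eq:unsat}
\beta'(x)+\gamma'(b-x)\le1\quad\text{for a.e. }x\in(0,b).
\end{equation}
Otherwise there are $x\in(0,b)$ and $y=b-x$ with $\beta'(x)+\gamma'(y)>1$, and both derivatives are positive. Split at $(x-\rho,y)$, where $\rho>0$ is small. The coarse model is admissible and has depth $b-\rho$. The fine model has depth $\rho$, with $\beta_2(r)\ge\beta'(x)r-o(\rho)$ and $\gamma_2(r)\ge\gamma'(y)r-o(\rho)$. So Lemma \ref{lem:ST} gives $I_1\le I-(1-o(1))\rho$, and
\[
I_1-\Phi(b-\rho)+\theta(b-\rho)\le I-\Phi(b)+\theta b-(\theta-o(1))\rho.
\]
This contradicts minimality, and proves \eqref{eq:unsat}.

Let $a:=\max\{x\in[0,b]:\beta(x)=0\}$. If $a=b$, then $I=\phi(b)\ge f(b)\ge\Phi(b)$, contrary to \eqref{eq:contra}. If $a<b$, take $k$ from Proposition \ref{prop:sum}. By \eqref{eq:unsat}, Lemma \ref{lem:Bes} applies to $\beta(a+\cdot)$, $\gamma$ and $k(a+\cdot)$, with $\lambda=b-a$. It gives
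\[
I-\phi(a)\ge\int_a^bk\ge\beta(b)+g(b-a).
\]
Adding the identity $I=\phi(b)-\beta(b)$, we find
\[
2I\ge\phi(a)+\phi(b)+g(b-a)\ge2\Phi(b).
\]
This again contradicts \eqref{eq:contra}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:single}]
We show that $\Phi(f_{t,u},g)=(t+g(u))/2$ for every $1$-gauge $g$. Write $f=f_{t,u}$, $x_0=1-t/2$ and $f^*(b)=f(b)-2(b-x_0)$. Then $2\Phi(f,g)-t$ is the minimum of $f(a)+f^*(b)+g(b-a)$. We have
\[
f(a)\ge\big(u-2(x_0-a)_+\big)_+,\qquad f^*(b)\ge\big(u-2(b-x_0)_+\big)_+.
\]
Hence $f(a)+f^*(b)\ge(u-(b-a))_+$. Since $g$ is non-decreasing and $1$-Lipschitz, the minimum is at least $g(u)$. Equality holds for $a=x_0-u/2$ and $b=x_0+u/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:proj}]
Suppose that each $\theta\in\sigma$ has a subset $\cP_\theta$ violating the conclusion. At least $\frac12\delta^\e|\cP|$ squares lie in $\cP_\theta$ for at least $M=\frac12\delta^\e|\sigma|$ values of $\theta$. Assign to each such square the tubes through its corner with those slopes. This is a configuration of type $(f,g,3\e)$ with $|\cT|\lesssim|\sigma|\delta^{-\Phi(f,g)+\eta}$. For small $\e$ it contradicts Theorem \ref{thm:main}, applied with $\eta/2$.
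\end{proof}

\section{Proof of Theorems \ref{thm:sumset}, \ref{thm:all} and \ref{thm:both}}\label{sec:others}

We first restate Proposition \ref{prop:sum} in terms of sets.

\begin{lem}\label{lem:sets}
For every model of depth $1$ and every $\e>0$, there are $E,S\in\cF$ with
\[
\|E(\cdot)-\beta\|_\infty\le\e,\qquad\|S(\cdot)-\gamma\|_\infty\le\e,\qquad|E\oplus S|\le I+\e.
\]
If $\gamma$ is positive, one may take $0\in S$, and moreover
\begin{equation}\label{eq:excess}
\phi(x)-2\beta(x)\le\phi(1)-2\beta(1)=2I-\phi(1),\qquad x\in[0,1].
\end{equation}
\end{lem}

\begin{proof}
Take $k$ from Proposition \ref{prop:sum} with $a=0$, and fix a large integer $q$. For $1\le i\le q$, choose compact sets
\[
E_i\subset\{x\in(0,1):i/q\le\beta'(x)<(i+1)/q\},
\]
each omitting measure at most $q^{-2}$. Define $S_j$ in the same way from $\gamma$. Then $k\ge\min\{1,(i+j)/q\}$ on $(E_i+S_j)\cap[0,1)$.

For small $\rho>0$, let $E_i^\rho,S_j^\rho\in\cF$ be the closed $\rho$-neighbourhoods of these sets in $[0,1]$. Write $G_N(c)=N^{-1}(\Z+[0,c])$, and put
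\[
E:=\bigcup_iE_i^\rho\cap G_N(i/q),\qquad S:=\bigcup_jS_j^\rho\cap G_N(j/q).
\]
Then $E+S\subset\bigcup_{i,j}(E_i^\rho+S_j^\rho)\cap G_N((i+j)/q)$. The sets $G_N(c)$ increase with $c$ and have density $\min\{1,c\}$. Consequently
\[
\limsup_{N\to\infty}|E\oplus S|\le\int_0^1\max_{i,j}\Big(\min\{1,(i+j)/q\}\,\mathbf 1_{E_i^\rho+S_j^\rho}\Big).
\]
Since the sets $E_i+S_j$ are compact, the limit of the right side as $\rho\to0$ is at most $\int k\le I$. In the same iterated limit, $E(x)$ converges uniformly to $\sum_i(i/q)|E_i\cap[0,x]|=\beta(x)+O(1/q)$, and likewise for $S$. This proves the first claim.

Suppose that $\gamma$ is positive. Then $\min S\to0$ as $\e\to0$, and translating $S$ by $-\min S$ changes $S(\cdot)$ and $|E\oplus S|$ by at most $\min S$. So we may take $0\in S$. Finally, there are arbitrarily small $y$ with $\gamma'(y)>0$. For such $y$ and $a<1$, Proposition \ref{prop:sum} gives
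\[
I-\phi(a)+\beta(a)\ge\int_a^{1-y}k(x+y)\,dx\ge\beta(1-y)-\beta(a).
\]
Letting $y\to0$ and using \eqref{eq:I} yields \eqref{eq:excess}.
\end{proof}

\begin{proof}[Proof of the estimate in Theorem \ref{thm:sumset}]
Suppose that there are counterexamples with $\e,\delta\to0$. Choose $(p,\ell)$ uniformly from $\cI$ and apply Lemma \ref{lem:reg}. As in Lemma \ref{lem:dict}(a), we obtain a model with $\beta\ge h$, $\gamma\ge g$ and
\[
I=H(p)+H(\ell)-H(p,\ell)\le\limsup\log\frac{|\cP||\cT|}{|\cI|}\le\Sigma(h,g)-\eta.
\]
But Lemma \ref{lem:sets} shows that $\Sigma(h,g)\le I$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:all}]
By Lemma \ref{lem:dict}(a), it suffices to bound $I$ for a model of depth $1$ with $\phi\ge f$ and $\gamma\ge g$. By \eqref{eq:excess}, $f(x)-2\beta(x)\le2I-f(1)$ for all $x$. The sets from Lemma \ref{lem:sets} therefore show that $\Delta(f,g)+f(1)/2\le I+(2I-f(1))$. That is, $I\ge f(1)/2+\Delta(f,g)/3$.
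\end{proof}

For Theorem \ref{thm:both} we need Kneser's inequality \cite{Kne}: non-empty $\sigma$-compact sets $U,V\subset\R/w\Z$ satisfy $|U+V|\ge\min\{w,|U|+|V|\}$.

\begin{lem}\label{lem:Frob}
Let $A\subset\R$ be the union of a closed right half-line and finitely many compact intervals. Let $S\subset[0,w]$ be compact, with $0,w\in S$ and $|S|=v$. Put $m_-=|A\cap(-\infty,0)|$ and $m_+=|[0,\infty)\setminus A|$. If
\[
|(A+S)\setminus A|\le d<v\qquad\text{and}\qquad u\le d+2\min\{m_-,m_+\},
\]
then $u/j+jv-w\le5d$ for some integer $j\ge1$.
\end{lem}

\begin{proof}
Let $D=(A+S)\setminus A$ and $V_i=[iw,(i+1)w)$. Put
\[
b_i=|A\cap V_i|,\qquad c_i=w-b_i,\qquad e_i=|D\cap(V_{i-1}\cup V_i)|.
\]
Then $e_i\le d$ and $\sum e_i\le2d$. The set $(A\cap V_{i-1})+S$ lies in $(A\cup D)\cap(V_{i-1}\cup V_i)$. Since $A+w\subset A\cup D$, each of its points is congruent modulo $w$ to a point of $A\cap V_i$ or of $D\cap(V_{i-1}\cup V_i)$. So Kneser's inequality gives
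\begin{equation}\label{eq:growth}
b_i\ge\min\{w,b_{i-1}+v\}-e_i\qquad\text{whenever }b_{i-1}>0.
\end{equation}
Let $i_0$ be the least index with $b_{i_0}>0$. As $d<v\le w$, \eqref{eq:growth} shows that $b_i>0$ and $c_i\le(c_{i-1}-v)_++e_i$ for all $i>i_0$. If $i_0\ge0$, then $m_-=0$ and $u\le d$, so $j=1$ works. Assume that $i_0<0$.

For $c\ge0$, set
\[
\psi(c):=\sum_{i\ge0}(c-iv)_+=\max_{j\ge1}\Big(jc-\frac{j(j-1)}2v\Big).
\]
Considering $c\ge v$ and $c<v$ separately, we see that $c+\psi((c-v)_++e)\le\psi(c+e)$ for $e\ge0$. By backward induction, a finitely supported non-negative sequence with $z_i\le(z_{i-1}-v)_++\e_i$ and $\e_i\ge0$ satisfies
\begin{equation}\label{eq:psi}
\sum_{i\ge0}z_i\le\psi\Big(z_0+\sum_{i\ge1}\e_i\Big).
\end{equation}

\emph{Case 1: $c_i<v$ for some $i_0\le i<0$.} Then $c_{i+1}\le e_{i+1}$, and \eqref{eq:psi} gives $m_+\le\psi(2d)=2d+(2d-v)_+$. Hence $u\le5d+2(2d-v)_+$. Since $v\le w$, we may take $j=1$ if $2d\le v$, and $j=2$ otherwise.

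\emph{Case 2: $c_i\ge v$ for all $i_0\le i<0$.} Now \eqref{eq:growth} gives $b_{i-1}\le(b_i-v)_++e_i$ for all $i<0$, and also $b_{-1}+c_0\le w-v+e_0$. Applying \eqref{eq:psi} in both directions,
\[
m_-\le\psi\Big(b_{-1}+\sum_{i<0}e_i\Big),\qquad m_+\le\psi\Big(c_0+\sum_{i>0}e_i\Big).
\]
The two arguments of $\psi$ sum to at most $w-v+2d$. So for some $j\ge1$,
\[
u\le d+2\psi\Big(\frac{w-v}2+d\Big)=d+j(w+2d-jv),
\]
and $u/j+jv-w\le3d$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:both}]
Consider a model of depth $1$ with $\phi\ge f_{t,u}$ and $\gamma\ge g_{\kappa,v,w}$. Put $d=2I-t$ and $x_0=1-t/2$. Then $d$ is the sum of the two numbers
\[
\phi(1)-t\qquad\text{and}\qquad\phi(1)-2\beta(1)=I-\beta(1).
\]
Both are non-negative, the second by \eqref{eq:excess} with $x=0$. We must show that $d<v$ implies $\Lambda\le5d$. By \eqref{eq:excess},
\begin{align*}
u\le\phi(x_0)&\le2\beta(x_0)+\big(\phi(1)-2\beta(1)\big)\\
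&=2\big(1-x_0-\beta(1)+\beta(x_0)\big)+\big(\phi(1)-t\big).
\end{align*}

Take $E$ and $S\ni0$ from Lemma \ref{lem:sets}, and set $A=(E\cup[1,\infty))-x_0$ and $S'=S\cap[0,w]$. Up to errors $O(\e)$, we have $|(A+S')\setminus A|\le d$ and $|S'|\ge v$, and the last display gives $u\le d+2\min\{m_-,m_+\}$. Apply Lemma \ref{lem:Frob} with $|S'|$ and $\max S'\le w$ in place of $v$ and $w$. The quantity $\Lambda$ is continuous, non-decreasing in $v$ and non-increasing in $w$. So letting $\e\to0$ gives $\Lambda\le5d$.
\end{proof}

\section{Sharpness of main results}\label{sec:sharp}

All the examples come from projections. Given a set $\cP$ and a slope set $\sigma$, let $\cT(p)$ contain, for each $\theta\in\sigma$, the tube with slope $\theta$ and intercept $(\pi_\theta p)_1$. Then $M=|\sigma|$, and
\[
|\cT|/M\le\max_{\theta\in\sigma}|\pi_\theta(\cP)|_\delta.
\]
In particular, the first example also shows that Corollary \ref{cor:proj} is sharp.

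\subsection{Sharpness of Theorem \ref{thm:main}}
We insert the lattice example of \cite{KM,Wolff} between two scales. Let $(a,b)$ attain the minimum in \eqref{eq:Phi}. For $c\ge0$, let $\mathcal G(c)=(n^{-1}\Z\cap[0,1))^2$, where $n$ is a power of two with $n^2\sim\delta^{-c}$. Put
\[
\cP:=\mathcal G(f(a))+\delta^a\mathcal G(f(b)-f(a))+\delta^b\mathcal G(f(1)-f(b)).
\]
For $x\in[a,b]$, a square of side $\delta^x$ contains a proportion
\[
\lesssim\delta^{\min\{f(a)+2(x-a),f(b)\}}\le\delta^{f(x)}
\]
of $\cP$. The same argument applies on $[0,a]$ and $[b,1]$. So $\cP$ is a $(\delta,f,O(1))$-set, and $|\cP|\sim\delta^{-f(1)}$.

Let $v=g(b-a)\le b-a$. There are $\sim\delta^{-v}$ fractions $r/q\in[0,1)$ with $q\le\delta^{-v/2}$, and they are $\delta^v$-separated. Let $\sigma$ consist of the points of $\delta\Z\cap[0,1)$ within $\delta^{b-a}$ of these fractions. An interval of length $\delta^y$ contains a proportion $\lesssim\delta^{\min\{y,v\}+(y-b+a)_+}\le\delta^{g(y)}$ of $\sigma$.

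If $\theta=r/q+O(\delta^{b-a})$, then $\pi_\theta$ maps the sum of the last two grids into $\lesssim q\,\delta^{-(f(b)-f(a))/2}$ intervals of length $\delta^b$. Hence
\[
|\pi_\theta(\cP)|_\delta\lesssim\delta^{-f(a)}\cdot\delta^{-(f(b)-f(a)+v)/2}\cdot\delta^{b-1}=\delta^{-\Phi(f,g)}.
\]
Thus $\Gamma(f,g)\le\Phi(f,g)$. This holds for all gauges, subadditive or not.

\subsection{Sharpness of Theorem \ref{thm:sumset}}
Let $\delta=2^{-m}$. For $E\in\cF$, let $\cC(E)$ be the set of sums $\sum\omega_i2^{-i}$, where $\omega_i\in\{0,1\}$ and $i$ runs over the integers $1\le i\le m$ with $i/m\in E$. Then $|\cC(E)|\sim\delta^{-|E|}$, and $\cC(E)$ is a $(\delta,E(\cdot),O(1))$-set. Here and below, constants may depend on the sets in $\cF$.

Let $E,S\in\cF$ and $G=E\oplus S$. If $X\in\cC(E)$, $Y\in\cC(G)$ and $\theta\in\cC(S)$, then
\[
Y-\theta X=\sum_{i/m\in G}c_i2^{-i}+O(m\delta)
\]
with integers $|c_i|\le m+1$. The terms belonging to one component $[x,x']$ of $G$ have $\lesssim m\delta^{x-x'}$ possible sums. Therefore
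\begin{equation}\label{eq:digit}
|\pi_\theta(\cC(E)\times\cC(G))|_\delta\le m^{O(1)}\delta^{-|G|},\qquad\theta\in\cC(S).
\end{equation}

Take $\cP=\cC(E)\times\cC(G)$, $\sigma=\cC(S)$ and $\cI=\{(p,T):T\in\cT(p)\}$. By \eqref{eq:digit}, $|\cI|\ge m^{-O(1)}\delta^{|G|}|\cP||\cT|$. Repeatedly delete any square or tube whose degree is less than a quarter of the original average degree on its side. At least half of $\cI$ survives. Each remaining square keeps a quarter of $\cC(S)$, and each remaining tube keeps an $m^{-O(1)}$-fraction of the first coordinates $\cC(E)$. If $E(\cdot)\ge h-\e/2$ and $S(\cdot)\ge g-\e/2$, the hypotheses of Theorem \ref{thm:sumset} hold for small $\delta$. So $\Sigma(h,g)$ cannot be increased.

\subsection{The upper bound in Theorem \ref{thm:all}}
Let $E,S$ be as in the definition of $\Delta(f,g)$, and put $r=\max_x(f(x)-2E(x))\ge0$. As $f(x)\le2x$, there is $x^*$ such that $E^+=E\cup[0,x^*]$ has $|E^+\setminus E|=r/2$. Then
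\[
2E^+(x)=\min\{2x,2E(x)+r\}\ge f(x).
\]
So $\cP=\cC(E^+)^2$ and $\sigma=\cC(S)$ give a configuration of type $(f,g,2\e)$. The set $\cP$ is covered by $O(\delta^{-r})$ translates of $\cC(E)^2$, and $E\subset E\oplus S$ because $0\in S$. By \eqref{eq:digit}, $|\cT|/M\le m^{O(1)}\delta^{-r-|E\oplus S|}$. Hence $\Gamma(f,g)\le f(1)/2+\Delta(f,g)$.

\subsection{The upper bounds in Theorem \ref{thm:both}}
Since $g_{\kappa,v,w}(y)\le\min\{y,v\}$, Corollary \ref{cor:single} gives the bound $v/2$. For the other bound we may therefore assume that $\Lambda<v$. Let $j$ minimise $u/j+jv$. Comparison with $j-1$ gives $j(j-1)v\le u$. Decreasing $w$ only increases the gauge, so we may also assume that $w=u/j+jv-\Lambda$.

Put $v'=v-\Lambda/j>0$, so that $u=j(w-jv')$. Then $w\ge(2j-1)v'$ and $w-v'\le2u/j$. Set
\[
\lambda:=\frac{w-(2j-1)v'}2\ge0,\qquad c:=\frac{(2j-1)(w-v')}2=(j-1)w+\lambda\le2u,
\]
and
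\[
A:=[2c,\infty)\cup\bigcup_{i=0}^{2j-2}[i(w-v'),\,iw+\lambda].
\]
Then $A+[w-v',w]\subset A$. The $i$th interval has length $\lambda+iv'$, and the gap after it has length $\lambda+(2j-2-i)v'$. So reflection about $c$ exchanges $A$ with its complement, up to finitely many points, and
\[
|[c,\infty)\setminus A|=|A\cap[0,c]|=j\lambda+\tfrac12j(j-1)v'=u/2.
\]

Let $x_0=1-t/2$. The assumption $4u\le\min\{t,2-t\}$ gives $c\le\min\{x_0,1-x_0\}$. Define
\[
E:=(A+x_0-c)\cap[0,1],\qquad S:=\big([0,\Lambda/j+\kappa]\cup[w-v',w]\big)\cap[0,1].
\]
Then $2E(x_0)=u$ and $2E(1)=t$, so $2E(\cdot)\ge f_{t,u}$. Also $S(w)\ge v$ and $S(y)\ge\kappa y$, so $S(\cdot)\ge g_{\kappa,v,w}$. Finally,
\[
|E\oplus S|\le t/2+(2j-1)(\Lambda/j+\kappa).
\]
Thus $\Delta(f_{t,u},g_{\kappa,v,w})\le2\Lambda+2j\kappa$, and the upper bound in Theorem \ref{thm:all} completes the proof.

\end{document}
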